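\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\fF}{\mathfrak F}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[All couplings localization from a typical jump]{All couplings localization and a sharp arithmetic transition for quasiperiodic potentials with a typical jump}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Anderson localization at every nonzero coupling for multi-frequency quasiperiodic operators whose sampling function jumps across a typical smooth hypersurface and is an arbitrary H\"older function on either side. Neither monotonicity, nor transversality, nor positivity of the Lyapunov exponent is assumed. The frequency must be Diophantine, with simultaneous approximation exponent less than one. This threshold is sharp: two-valued potentials are localized at all couplings below it and have purely singular continuous spectrum at all couplings above it. An analogous transition holds in one frequency for level sets of typical H\"older functions.
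\end{abstract}
\maketitle

\section{Introduction}

This paper shows that a discontinuity alone can localize a quasiperiodic operator, however weak the potential. The operators act on $\ell^2(\Z)$ by
\[
(H_\lambda(x)\psi)(n)=\psi(n+1)+\psi(n-1)+\lambda f(x+n\alpha)\psi(n).
\]
Here $f:\T^d\to\R$ is bounded, $x\in\T^d=\R^d/\Z^d$, and $1,\alpha_1,\dots,\alpha_d$ are rationally independent.

For analytic $f$ and almost every $\alpha$, localization follows from positivity of the Lyapunov exponent $L(E)$ \cite{BG}, but at small coupling the spectrum is absolutely continuous; see the survey \cite{D}. A jump changes the picture. For $d=1$, Damanik and Killip \cite{DK} proved that a piecewise continuous $f$ with a jump has $L(E)>0$ for Lebesgue almost every $E$, at all couplings. This does not decide between point and singular continuous spectrum, and both occur.

Point spectrum at all couplings has been obtained from monotonicity. Jitomirskaya and Kachkovskiy \cite{JK1,JK2} treated functions that increase at a definite rate on $[0,1)$. Jitomirskaya, Levi and Stoiber \cite{JLS} allowed flat pieces and, for restricted couplings, slightly negative slopes. They also suggested that their non-monotone examples should be localized at large, or even all, couplings. In these works the finite-volume eigenvalues move with the phase at a speed bounded below, so the integrated density of states is Lipschitz.

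The opposite extreme is an indicator function $f=\mathbf 1_W$, the cut-and-project model of a quasicrystal with window $W$. Its finite-volume eigenvalues are piecewise constant in the phase. The classical results for $d=1$ give singular continuous spectrum \cite{DP,DKL}. For $d\ge2$, the density of states is singular for broad classes of codings \cite{ADZ}, and special windows in $\T^2$ give spectrum of zero measure \cite{CDFG}.

We consider
\begin{equation}\label{eq:f}
f(y)=\begin{cases}f_+(y),&h(y)>0,\\ f_-(y),&h(y)\le0,\end{cases}
\end{equation}
where $f_\pm$ are \emph{arbitrary} H\"older functions on $\T^d$. Only the function $h$, which places the jump, is required to be typical. This is meant in the sense of prevalence \cite{HSY}. Section~\ref{sec:measure} fixes an explicit compactly supported probability measure $\PP$ on $C^\infty(\T^d)$, and one on each $C^\gamma(\T^d)$, $0<\gamma<1$. A property holds for \emph{typical} $h$ if, for every $h_0$ in the space, it holds for $h=h_0+\xi$ with $\PP$-almost every $\xi$.

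As usual, $\alpha$ is \emph{Diophantine} if $\|m\cdot\alpha\|\ge c|m|^{-A_0}$ for some $c,A_0>0$ and all nonzero $m\in\Z^d$. The decisive quantity is the exponent of simultaneous approximation,
\[
\omega(\alpha)=\limsup_{q\to\infty}\frac{\log(1/\|q\alpha\|)}{\log q}.
\]
Almost every $\alpha$ is Diophantine with $\omega(\alpha)=1/d$.

We say that $H_\lambda$ is \emph{localized} if $L(E)>0$ for all but finitely many $E$ and, for almost every $x$, the operator $H_\lambda(x)$ has pure point spectrum and each eigenfunction satisfies
\begin{equation}\label{eq:decay}
\lim_{|n|\to\infty}\frac{\log\big(|\psi(n)|^2+|\psi(n-1)|^2\big)}{2|n|}=-L(E)<0 .
\end{equation}

\begin{theorem}\label{thm:1}
Let $d\ge2$, let $\alpha$ be Diophantine with $\omega(\alpha)<1$, and let $f_\pm$ be H\"older continuous. For typical $h\in C^\infty(\T^d)$, if the function \eqref{eq:f} is discontinuous, then $H_\lambda$ is localized for every $\lambda\ne0$.
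\end{theorem}

\begin{remark}
\begin{enumerate}
\item The null set of excluded $h$ may depend on $\alpha$ and $f_\pm$, but not on $\lambda$. The number of energies with $L(E)=0$ is bounded independently of $\lambda$.
\item Typical functions are dense. So any smooth domain can be deformed, by an arbitrarily $C^\infty$-small amount, into a domain $\{h>0\}$ to which the theorem applies.
\item Parameters in the sampling function have been used by Chan \cite{Chan} and Chulaevsky \cite{Chu}, who vary the \emph{values} of $f$ and work at large coupling. Here the values $f_\pm$ are never changed.
\end{enumerate}
\end{remark}

The condition on $\omega(\alpha)$ marks a true transition.

\begin{theorem}\label{thm:2}
Let $d\ge2$ and fix $\alpha$. For typical $h\in C^\infty(\T^d)$, if $f=\mathbf 1_{\{h>0\}}$ is not constant, then the following hold for every $\lambda\neq0$.
\begin{enumerate}
\item If $\alpha$ is Diophantine and $\omega(\alpha)<1$, then $H_\lambda$ is localized.
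\item If $\omega(\alpha)>1$, then $H_\lambda(x)$ has purely singular continuous spectrum for almost every $x$.
\end{enumerate}
\end{theorem}

For $d=2$, Khintchine's transference principle \cite[Ch.~IV]{Sch} shows that $\omega(\alpha)<1$ implies the Diophantine condition, so only $\omega(\alpha)=1$ is left undecided. In \cite{JK2,JLS} the transition takes place at an exponential rate of approximation, which depends on the energy and the coupling. Here it takes place at a polynomial rate, which depends on neither. Part (2) is the classical argument of Delyon and Petritis \cite{DP}; the new statement is part (1).

If $d=1$, then $\omega(\alpha)\ge1$ for all $\alpha$. Rougher windows move the threshold and make localization possible there too.

\begin{theorem}\label{thm:3}
Let $d\ge1$ and $0<\gamma<1$, and fix $\alpha$. For typical $h\in C^\gamma(\T^d)$ and almost every $y_0\in\T^d$, the following hold for $f=\mathbf 1_{\{h>h(y_0)\}}$ and every $\lambda\ne0$.
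\begin{enumerate}
\item If $\alpha$ is Diophantine and $\omega(\alpha)<1/\gamma$, then $H_\lambda$ is localized.
\item If $\omega(\alpha)>1/\gamma$, then $H_\lambda(x)$ has purely singular continuous spectrum for almost every $x$.
\end{enumerate}
\end{theorem}

In the localized two-valued cases the density of states is carried by a set of Hausdorff dimension zero (Remark~\ref{rem:dim}). Thus no Wegner estimate of H\"older type can hold. We make no claim about an individual window, such as a disc.

\medskip
The proof reduces everything to one property of transfer matrices. For an integer interval $I$, let $X(I)$ be the logarithm of the norm of the transfer matrix across $I$. Section~\ref{sec:scales} fixes lengths $\ell_k$, numbers $M_k=\ell_k^{o(1)}$ tending to infinity, and $W_k=M_k^4\ell_k$. Call an interval $J=[t-n,t+n)$, with midpoint $t$, \emph{$k$-admissible} if $2\ell_k\le|J|\le M_k^3\ell_k$. Call it \emph{$k$-additive} if, with $R=[t,t+\ell_k)$,
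\begin{equation}\label{eq:add}
X(R)\ge M_k,\qquad X(J)\ge X([t-n,t))+X([t,t+n))-5X(R).
\end{equation}
For fixed $\lambda$ the property reads as follows.
\begin{itemize}
\item[$\cB$:] There are a finite set $\cE\subset\R$ and sets $\Omega_k\subset\T^d$, with $|\Omega_k|\le2^{1-k^4}$ for large $k$, such that for every $E\notin\cE$, all $k\ge k(E)$ and every $x$ the following holds. If two disjoint $k$-admissible intervals have midpoints $t,t'$ with $|t-t'|\le W_k/2$ and $x+t\alpha,\,x+t'\alpha\notin\Omega_k$, then at least one of them is $k$-additive.
\end{itemize}

\begin{proposition}\label{prop:main}
If $f$ is Riemann integrable and $\cB$ holds, then $H_\lambda$ is localized.
\end{proposition}

The growth in \eqref{eq:add} is very far from linear. A recursion for a small fractional moment of $X$ upgrades it to $L(E)>0$. Decay of eigenfunctions then follows by the two-interval scheme familiar from \cite{J}.

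To verify $\cB$ we use the sites at which the orbit passes very close to $\{h=0\}$. On a stretch that is not too long, these sites fall on either side of the jump like independent fair coins. They play the role of the free sites of Bourgain and Kenig \cite{BK}. We exploit them through a spectral gap in $L^2(\R^2)$, a method used for independent potentials by Shubin, Vakilian and Wolff \cite{SVW} and for non-stationary products by Goldsheid \cite{Go}.

The main obstacle is that free sites are isolated. A solution may nearly vanish at all of them, and then the coins have no effect. This is a quantitative form of the problem of common Dirichlet eigenvalues met in \cite{JLS}, where it is solved by the combinatorics of return words on the circle. Our solution is different. At one fixed scale, exact degeneracy on a sizable set of phases occurs for only finitely many energies. The free sites of each scale are a random sample of those of the previous scale, \emph{independent of the potential}. The Pl\"ucker identity then carries nondegeneracy from each scale to the next, with a loss we can afford.

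Section~\ref{sec:setting} sets up the notation and the measure $\PP$. Proposition~\ref{prop:main} is proved in Section~\ref{sec:loc}, and $\cB$ in Section~\ref{sec:B}. Section~\ref{sec:thms} deduces the theorems. The appendix contains two estimates on random matrices.

\section{Setting and assumptions}\label{sec:setting}

\subsection{Notation}
We write $\|y\|$ for the distance to the integer lattice in the maximum norm, $|B|$ for Lebesgue measure, and $x_j=x+j\alpha$. For $u,v\in\R^2$, $u\wedge v$ is their determinant. Put
\[
S_j=\begin{pmatrix}E-\lambda f(x_j)&-1\\1&0\end{pmatrix},\qquad T_{[a,b)}=S_{b-1}\cdots S_a,\qquad X(I)=\log\|T_I\|.
\]
If $H_\lambda(x)\psi=E\psi$, then $\Psi(j)=(\psi(j),\psi(j-1))$ satisfies $\Psi(b)=T_{[a,b)}\Psi(a)$. The function $X$ is subadditive, and $0\le X(I)\le C_0|I|$ with $C_0=C_0(E,\lambda)\ge1$. Finally,
\[
L(E)=\lim_n\frac1n\int X([0,n))\,dx=\inf_n\frac1n\int X([0,n))\,dx .
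\]

\subsection{Scales}\label{sec:scales}
Let
\[
b_k=\lfloor2^{\sqrt k}\rfloor,\quad M_k=2^{b_k},\quad \delta_k=\frac1{M_1\cdots M_{k-1}},\quad \ell_k=\frac{M_k^2}{\delta_k},\quad W_k=\frac{M_k^6}{\delta_k},\quad N_k=\frac{M_k^{15}}{\delta_k}.
\]
Since $b_{k+1}-b_k\sim b_k\log 2/(2\sqrt k)$, for large $k$ we have
\begin{equation}\label{eq:scales}
c\sqrt k\,b_k\le\log_2\frac1{\delta_k}\le(k-1)b_k,\qquad \frac{\ell_{k+1}}{\ell_k}=\frac{M_{k+1}^2}{M_k}\ge M_k,\qquad \ell_{k+2}\le M_k^3\ell_k,
\end{equation}
and the ratios $\ell_{k+1}/\ell_k$ are strictly increasing powers of $2$. For any fixed $C,\varepsilon>0$ and large $k$, both $2^{k^C}$ and $\log N_k$ are smaller than $M_k^\varepsilon$. We use this without comment.

An integer $m$ has \emph{level} $k$ if $\ell_{k+1}<2^m\le\ell_{k+2}$. For large $k$, intervals of length $2^m$ are then $k$-admissible, and at most $3b_k$ integers have level $k$.

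\subsection{The measure}\label{sec:measure}
For $r=2^{-n}\le1/4$ let $\cD(r)$ be the partition of $\T^d$ into dyadic cubes of side $r$. Fix a smooth function with values in $[0,1]$, equal to $1$ on the unit cube and supported in the concentric cube of side $2$. Let $\varphi_Q$ be its rescaling to $Q\in\cD(r)$. For each $r$, at most $3^d$ of the $\varphi_Q$ are nonzero at any point.

We label the smooth case by $\gamma=1$. Let $\PP$ be the law of
\begin{equation}\label{eq:xi}
\xi=\zeta_0+\zeta+\sum_{k\ge1}a_k\sum_{Q\in\cD(r_k)}\xi_{k,Q}\,\varphi_Q,\qquad a_k=M_k^{16}\delta_k,\quad r_k=M_k^{-\lfloor k^{1/4}\rfloor},
\end{equation}
where
\[
\zeta(y)=\sum_{l=1}^d(\zeta_l\cos2\pi y_l+\zeta_l'\sin2\pi y_l)\ \ (\gamma=1),\qquad
\zeta=\sum_{n\ge2}\frac{2^{-\gamma n}}{n^2}\sum_{Q\in\cD(2^{-n})}\zeta_Q\varphi_Q\ \ (\gamma<1).
\]
All the coefficients, including the constant $\zeta_0$, are independent and uniform on $[-1,1]$. By \eqref{eq:scales}, $\sum a_kr_k^{-p}<\infty$ for every $p$. So $\PP$ has compact support in $C^\infty$, respectively $C^\gamma$. From now on $h=h_0+\xi$ with $h_0$ fixed. Then $|h(y)-h(y')|\le C\|y-y'\|^\gamma$ with a nonrandom $C$.

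\begin{lemma}\label{lem:density}
The variable $h(y)$ has density at most $1/2$, even conditionally on all coefficients other than $\zeta_0$. For every $\gamma'>\gamma$, the pair $(h(y),h(y'))$ has density at most $C\|y-y'\|^{-\gamma'}$.
\end{lemma}
\begin{proof}
The first claim is clear. For the second, it suffices to find a term of $\zeta$ whose basis function takes values at $y$ and $y'$ differing by at least $c\|y-y'\|^{\gamma'}$. One then changes variables in its coefficient and $\zeta_0$. If $\gamma=1$, a sine or cosine will do. If $\gamma<1$, take the cube $Q\ni y$ of side between $\|y-y'\|/4$ and $\|y-y'\|/2$.
\end{proof}

\subsection{Arithmetic and standard facts}

\begin{lemma}\label{lem:arith}
\textup{(a)} If $\gamma\omega(\alpha)<1$, there are $\gamma'>\gamma$ and $c,C>0$ such that for all $N$ and $r\le1$,
\[
\sum_{1\le q\le N,\ \|q\alpha\|\le r}\|q\alpha\|^{-\gamma'}\le CNr^c .
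\]
\textup{(b)} If $\alpha$ is Diophantine, there is $A$ such that for every union $B$ of cubes of $\cD(\rho)$, every $x$, every integer $\ell\ge1$ and every $n\ge(\ell/\rho)^A$,
\[
\#\{0\le j<n:\ x+j\ell\alpha\in B\}\le2n|B|.
\]
\end{lemma}
\begin{proof}
(a) Choose $\tau>\omega(\alpha)$ and $\gamma'>\gamma$ with $\gamma'\tau<1$. The integers $q\ge0$ with $\|q\alpha\|\le\rho$ are $c\rho^{-1/\tau}$-separated and include $0$. So at most $CN\rho^{1/\tau}$ of them lie in $[1,N]$. Sum over $\rho=2^{-i}r$.

(b) By the Erd\H os--Tur\'an--Koksma inequality \cite[Theorem 1.21]{DT}, the discrepancy of these $n$ points is at most $C(H^{-1}+H^d(\ell H)^{A_0}/n)$ for every $H\in\mathbb N$. For $H$ a large multiple of $\rho^{-d}$ and $A$ large, this is at most $\rho^d$.
\end{proof}

We also use the following facts.
\begin{enumerate}
\item[(F1)] Spectral measures are carried by the energies that admit a nonzero polynomially bounded solution. A fixed energy is not an eigenvalue for almost every $x$. See \cite{CFKS}.
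\item[(F2)] Birkhoff averages of a Riemann integrable function under the rotation by $n\alpha$, $n\geq1$, converge uniformly. By subadditivity, if $f$ is Riemann integrable and $\varepsilon>0$, then $X(I)\le(L(E)+\varepsilon)|I|$ for all $x$ and all sufficiently long $I$.
\item[(F3)] Given $m$ real polynomials of degree at most $D$ in at most three variables, the sets on which all their signs are constant have at most $(CmD)^3$ connected components in total \cite{PR}. We call these components \emph{cells}.
\end{enumerate}

\section{Proof of Proposition \ref{prop:main}}\label{sec:loc}

\subsection{Positivity of the Lyapunov exponent}
Fix $E\notin\cE$ and suppose that $L(E)=0$. Let $m$ have level $k$, with $k$ large. By $\cB$, among $M_k/2$ consecutive intervals of length $2^m$, at most one is both non-additive and has its midpoint $t$ with $x_t\notin\Omega_k$. Integrating in $x$, we see that $[0,2^m)$ is $k$-additive outside a set of phases of measure at most
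\[
|\Omega_k|+2/M_k\le\eta_k:=2^{2-k^4}.
\]
By translation, also $X([0,\ell_k))\ge M_k$ outside a set of measure $\eta_k$.

For $0<s\le1$ put $u(n)=\int\big(X([0,n))/n\big)^s\,dx\le C_0$. The function $t\mapsto t^s$ is subadditive and concave, so \eqref{eq:add} gives
\[
u(2^{m-1})\le u(2^m)+(5\ell_k/2^m)^s\,u(\ell_k)+C_0\eta_k .
\]
By Jensen's inequality $u(n)\to0$. Summing over all $m$ with $2^m>\ell_{k+1}$, we get
\[
u(\ell_{k+1})\le\sum_{i\ge k}\Big(\frac Cs\Big(\frac{\ell_i}{\ell_{i+1}}\Big)^su(\ell_i)+3C_0b_i\eta_i\Big).
\]
Let $U_k=\sup_{i\ge k}u(\ell_i)$. Since the ratios $\ell_{i+1}/\ell_i$ at least double at each step,
\begin{equation}\label{eq:rec}
U_{k+1}\le\frac C{s^2}\Big(\frac{\ell_k}{\ell_{k+1}}\Big)^sU_k+2^{-k^4/2}.
\end{equation}
Here we used that the right side decreases in $k$. Neither $C$ nor the required size of $k$ depends on $s$.

Take a large even $K$, and set $s=K^2/b_K$ and $w_k=\ell_k^sU_k$. Then
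\[
C/s^2\le2^K,\qquad \ell_K^s\le2^{(K+1)K^2},\qquad \ell_{K/2}^s\le2 .
\]
Thus $w_{K/2}\le2C_0$, and \eqref{eq:rec} gives $w_{k+1}\le2^Kw_k+1$ for $K/2\le k<K$. Hence $w_K\le(2C_0+1)2^{K^2/2}$. On the other hand,
\[
w_K\ge\int X([0,\ell_K))^s\,dx\ge\tfrac12M_K^s=2^{K^2-1}.
\]
This is a contradiction for large $K$. So $L(E)>0$.

\subsection{Growth on one of two intervals}

\begin{lemma}\label{lem:two}
For almost every $x$, every $E\notin\cE$, $\varepsilon>0$ and $K\in\mathbb N$, and all large $p$, the following holds. Of any two disjoint intervals among
\[
I_i=[(i-1)2^{p-1},(i+1)2^{p-1}),\qquad|i|\le K,
\]
at least one satisfies $X(I_i)\ge(L(E)-\varepsilon)2^p$.
\end{lemma}
\begin{proof}
By the maximal ergodic theorem, the statement
\begin{equation}\label{eq:max}
\#\{|i|\le n:\ x+i2^{m-1}\alpha\in\Omega_k\}\le2^{-k}n\quad\text{for all }n\ge1
\end{equation}
fails on a set of measure at most $C2^k|\Omega_k|$. This is summable over the pairs $(k,m)$ with $2\le2^m\le W_k$. So for almost every $x$, \eqref{eq:max} holds for all such pairs with $k$ large. Fix such an $x$. This choice does not involve $E$.

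Let $I$ be one of the $I_i$. Bisect it repeatedly, down to intervals of length $2^{m_0}$. The \emph{loss} of a bisected interval $J$ with halves $J_\pm$ is $X(J_-)+X(J_+)-X(J)$. It is always at most $C_0|J|$, and at most $5C_0\ell_k$ if $J$ is $k$-additive. Now $X(I)$ equals the sum of $X$ over the final intervals minus the sum of all losses. For fixed $m_0$ and large $p$, the first sum is at least $(L(E)-\varepsilon/3)2^p$ by (F2).

Consider the bisected intervals of length $2^m$, where $m$ has level $k$. If $m_0$ is large, $\cB$ and \eqref{eq:max} apply. At most $2^{-k}(K+1)2^{p-m}$ of these intervals have a midpoint $t$ with $x_t\in\Omega_k$. Among the others, the non-additive ones are $W_k/2$-separated, so they number at most $1+2^{p-m+1}/M_k$. The total loss at length $2^m$ is therefore at most
\[
C\,(K2^{-k}2^p+2^m).
\]
Since $\sum_kb_k2^{-k}<\infty$, we can fix $m_0$ and $w$, independently of $p$, so that the total loss from $m_0<m\le p-w$ is at most $\varepsilon2^p/3$.

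For the remaining values $p-w<m\le p$, let $k$ be the level of $p$. If $p$ is large, all these intervals are $k$-admissible. Moreover $2^{-k}(K+1)2^w<1$, so by \eqref{eq:max} none of their midpoints has $x_t\in\Omega_k$. If all of them are $k$-additive, their total loss is at most $2^w5C_0\ell_k\le\varepsilon2^p/3$, and $X(I)\ge(L(E)-\varepsilon)2^p$. Finally, $(K+1)2^p\le W_k/2$. So by $\cB$, two disjoint $I_i$ cannot both contain a non-additive one.
\end{proof}

\subsection{Decay of eigenfunctions}
For $a<j<b$, every solution satisfies
\begin{equation}\label{eq:three}
\|T_{[a,b)}\|\,|\Psi(j)|\le\|T_{[a,j)}\|\,|\Psi(b)|+\|T_{[j,b)}\|\,|\Psi(a)|.
\end{equation}
To see this, choose unit vectors $v,w$ with $|T_{[a,b)}v\wedge w|=\|T_{[a,b)}\|$. Put $v'=T_{[a,j)}v$ and $w'=T_{[j,b)}^{-1}w$. Then use $(v'\wedge w')\Psi(j)=(\Psi(j)\wedge w')v'+(v'\wedge\Psi(j))w'$ and the invariance of $\wedge$ under $\mathrm{SL}(2,\R)$.

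Let $x$ be as in Lemma~\ref{lem:two}, and let $\psi\neq0$ be a polynomially bounded solution with $E\notin\cE$. Write $L=L(E)>0$. Take $\varepsilon<L/3$ and a large $K$ divisible by $8$, and put $y_i=|\Psi(i2^{p-1})|$. If $p$ is large and $X(I_i)\ge(L-\varepsilon)2^p$, then \eqref{eq:three} and (F2) give
\begin{equation}\label{eq:y}
y_i\le e^{-(L-3\varepsilon)2^{p-1}}(y_{i-1}+y_{i+1}).
\end{equation}
For $i=0$ this is impossible when $p$ is large, because $y_0>0$ is fixed. By the lemma, \eqref{eq:y} holds for $2\le|i|\le K$.

Given a large $j>0$, choose $p$ so that $i=\lfloor j/2^{p-1}\rfloor\in[K/4,K/2)$. Iterate \eqref{eq:y} $i-1$ times and use $|\Psi(j)|\le e^{C_02^{p-1}}y_i$. This gives
\[
\limsup_{j\to\infty}j^{-1}\log|\Psi(j)|\le-(L-3\varepsilon)(1-8/K)+4C_0/K .
\]
Let $K\to\infty$ and $\varepsilon\to0$. Negative $j$ are treated in the same way. The matching lower bound follows from (F2) and $\|T_I^{-1}\|=\|T_I\|$. This proves \eqref{eq:decay}. By (F1), for almost every $x$ the finite set $\cE$ has no spectral weight and the spectrum is pure point. \qed

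\section{Additivity of transfer matrix growth}\label{sec:B}

In this section $f$ is given by \eqref{eq:f} and $g=f_+-f_-$. Rescaling $\lambda$, we assume $|f_\pm|\le1/2$.

\begin{theorem}\label{thm:B}
Let $0<\gamma\le1$, let $\alpha$ be Diophantine with $\gamma\omega(\alpha)<1$, and let $f_\pm$ be H\"older continuous. Almost surely $f$ is Riemann integrable, and if
\begin{equation}\label{eq:jump}
\liminf_{\delta\to0}\ \delta^{-1}\big|\{y:\ |h(y)|\le\delta,\ g(y)\ne0\}\big|>0,
\end{equation}
then $\cB$ holds for every $\lambda\ne0$.
\end{theorem}

By Lemma~\ref{lem:density}, the closed sets $\{h=0\}$ and $\{|h|=\delta_k\}$ are almost surely null. This gives Riemann integrability.

\subsection{Free sites}
Put
\[
\sigma_j=\mathbf 1_{\{h(x_j)>0\}},\qquad F_k=\{j\in\Z:\ |h(x_j)|\le\delta_k\}.
\]
We call $\sigma_j$ the \emph{sign} of $j$, and the elements of $F_k$ the \emph{free sites} of scale $k$. The potential is $\lambda f_-(x_j)+\lambda g(x_j)\sigma_j$.

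\begin{lemma}\label{lem:free}
Let $k$ be large, let $x\in\T^d$, and let $\Lambda$ be an interval with $|\Lambda|\le N_k$. There are a $\sigma$-algebra $\fF$ and an event $G\in\fF$, with $\PP(G^c)\le3/M_k$, such that on $G$:
\begin{enumerate}
\item the set $F_k\cap\Lambda$ and the signs on $\Lambda\setminus F_k$ are determined by $\fF$;
\item conditionally on $\fF$, the values $h(x_j)$, $j\in F_k\cap\Lambda$, are independent and uniform on $[-\delta_k,\delta_k]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $h^*$ be $h$ without the $k$-th term of the series in \eqref{eq:xi}, so that $|h-h^*|\le3^da_k$. Call $j\in\Lambda$ \emph{sensitive} if $|h^*(x_j)|\le2\cdot3^da_k$. The other sites are not free, and their signs are determined by $h^*$.

Let $G_1$ be the event that $\|x_i-x_j\|>2r_k$ for all distinct sensitive $i,j$. At a sensitive site $|h(x_j)|\le3^{d+1}a_k$. So Lemmas~\ref{lem:density} and~\ref{lem:arith}(a) give
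\[
\PP(G_1^c)\le C(N_ka_k)^2r_k^c=CM_k^{62}r_k^c\le1/M_k .
\]

Let $Q_j\in\cD(r_k)$ contain $x_j$. On $G_1$, for sensitive $j$, the function $\varphi_{Q_j}$ equals $1$ at $x_j$ and vanishes at $x_i$ for every other sensitive $i$. Reveal the coefficients of $h^*$, and then all $\xi_{k,Q}$ except the $\xi_{k,Q_j}$ with $j$ sensitive. At the sensitive sites, the values $h(x_j)=c_j+a_k\xi_{k,Q_j}$ are now independent and uniform on known intervals $[c_j-a_k,c_j+a_k]$. Finally reveal, for each of them, whether it lies below, inside or above $[-\delta_k,\delta_k]$. This defines $\fF$.

Let $G$ be the part of $G_1$ on which $|c_j|\le a_k-\delta_k$ for all $j\in F_k\cap\Lambda$. Both claims hold on $G$. On $G_1\setminus G$, some $j\in\Lambda$ has $|h(x_j)|\le\delta_k$ and $|\xi_{k,Q_j}|\ge1-2\delta_k/a_k$. By Lemma~\ref{lem:density} this has probability at most $2N_k\delta_k^2/a_k=2/M_k$.
\end{proof}

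Let $\phi_k(x)=\#(F_k\cap[0,\ell_k))$. Lemmas~\ref{lem:density} and~\ref{lem:arith}(a) give $\EE\phi_k(x)^2\le C(\ell_k\delta_k)^2=CM_k^4$. By Markov's inequality and Borel--Cantelli, almost surely
\begin{equation}\label{eq:second}
\int\phi_k^2\,dx\le k^2M_k^4\qquad\text{for all large }k .
\end{equation}

\subsection{Visible pairs}
Let $e=(0,1)$. It is the value of $\Psi(j)$ for a solution vanishing at $j$. For $j<j'$ put
\[
D(j,j')=\lambda\,g(x_j)\,g(x_{j'})\,\big(T_{[j,j')}e\wedge e\big).
\]
Up to sign, the last factor is the Dirichlet determinant of the sites strictly between $j$ and $j'$. In particular it is a nonzero polynomial in $E$ of degree $j'-j-1$.

For any $a\le j$ we have $D(j,j')=\lambda\,v_j\wedge v_{j'}$, where $v_j=g(x_j)T_{[a,j)}^{-1}e$. So for $j<j'<l<l'$ the Pl\"ucker identity holds:
\begin{equation}\label{eq:plucker}
D(j,j')D(l,l')=D(j,l)D(j',l')-D(j,l')D(j',l).
\end{equation}

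Call the pair $(j,j')$ \emph{$s$-visible} if $|D(j,j')|\ge s$. Let $n_k(I,s)$ be the largest $n$ for which there are sites
\[
j_1<j_1'<j_2<j_2'<\dots<j_n<j_n'\quad\text{in }F_k\cap I
\]
with all pairs $(j_i,j_i')$ $s$-visible.

Write $\Lambda_k=[0,\ell_{k+1})$. The \emph{$k$-pattern} of $x$ consists of the signs on $\Lambda_k$ and the sets $F_k\cap\Lambda_k$, $F_{k+1}\cap\Lambda_k$. Let $\rho_k=N_k^{-\lceil2/\gamma\rceil}$.

\begin{lemma}\label{lem:sample}
Almost surely, for all large $k$ there is a union $\Gamma_k$ of cubes of $\cD(\rho_k)$, with $|\Gamma_k|\le M_k^{-1/2}$, such that:
\begin{enumerate}
\item the $k$-pattern is constant on each of the other cubes;
\item the set $B_k^*$ of those $x\notin\Gamma_k$ for which the implication
\begin{equation}\label{eq:sample}
n_k(\Lambda_k,s)\ge M_k^2\ \Longrightarrow\ n_{k+1}(\Lambda_k,s/2)\ge\frac{n_k(\Lambda_k,s)}{100M_k}
\end{equation}
fails for some $E,\lambda\in\R$ and $s>0$ has measure at most $e^{-\sqrt{M_k}}$.
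\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:free} to $\Lambda_k$ at the center $x_Q$ of each $Q\in\cD(\rho_k)$. Put $Q$ into $\Gamma_k$ if $G$ fails or if the pattern is not constant on $Q$. In the second case some $h(x_Q+j\alpha)$, $j\in\Lambda_k$, lies within $C\rho_k^\gamma\le CN_k^{-2}$ of $\{0,\pm\delta_k,\pm\delta_{k+1}\}$. Hence $\EE|\Gamma_k|\le C/M_k$.

Fix $x\in Q$. To bound $\PP(x\in B_k^*)$, we may work on $G$ and compute \eqref{eq:sample} from the pattern of $x_Q$ and the nonrandom numbers $f_\pm(x_j)$. Condition on $\fF$ and on all the signs. This fixes each $D(j,j')$ as a polynomial in $(E,\lambda)$. The sign and the modulus of a symmetric variable are independent. So each site of $F_k\cap\Lambda_k$ still belongs to $F_{k+1}$ with probability $1/M_k$, independently of the others.

Fix $(E,\lambda,s)$ with $n=n_k(\Lambda_k,s)\ge M_k^2$, and fix $n$ pairs as in the definition. Say that a pair is \emph{hit} if exactly one of its sites is in $F_{k+1}$. Pairs are hit independently, with probability at least $1/M_k$. Given which pairs are hit, the surviving sites are independent and uniform within their pairs.

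Group the hit pairs consecutively in twos. If $(j,j')$ and $(l,l')$ form a group, then by \eqref{eq:plucker} at least one of the four pairs in $\{j,j'\}\times\{l,l'\}$ is $s/2$-visible. So the two survivors of a group form an $s/2$-visible pair with probability at least $1/4$. Two applications of Chernoff's bound give at least $n/(100M_k)$ such pairs, except with probability $Ce^{-cn/M_k}\le Ce^{-cM_k}$.

It suffices to test one triple $(E,\lambda,s)$ in each cell of the polynomials $s$, $D(j,j')^2-s^2$ and $4D(j,j')^2-s^2$. By (F3) there are at most $N_k^C$ cells. Thus $\EE|B_k^*|\le N_k^Ce^{-cM_k}$. Markov's inequality and Borel--Cantelli finish the proof.
\end{proof}

Here and below, quantifiers over $E,\lambda,s$ define semialgebraic conditions on finitely many numbers, so the sets involved are measurable.

\subsection{Unique continuation}
Call an interval $R$ of length $\ell_k$ \emph{$k$-active} if
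\[
\#(F_k\cap R)\le M_k^{5/2}\qquad\text{and}\qquad n_k(R,M_k^{-1/10})\ge M_k^{19/10}.
\]

\begin{proposition}\label{prop:active}
Almost surely, if \eqref{eq:jump} holds, there are sets $Y_k\subset\T^d$ with $|Y_k|\le2^{-k^4}$ for large $k$, and finite sets $\cE_\lambda\subset\R$ of bounded cardinality, with the following property. If $\lambda\neq0$, $E\notin\cE_\lambda$ and $k\ge k(E,\lambda)$, then $[0,\ell_k)$ is $k$-active for every $x\notin Y_k$.
\end{proposition}
\begin{proof}
Fix $h$ with the almost sure properties found so far. For $i\le k$, cut $[0,\ell_k)$ into \emph{$i$-blocks} of length $\ell_i$. The \emph{phase} of a block with left endpoint $a$ is $x_a$.

\emph{Step 1: the sets $Y_k$.} Put $x$ into $Y_k$ if one of the following holds:
\begin{itemize}
\item $\phi_k(x)>M_k^{5/2}$;
\item for some $k/2\le i<k$, more than a fraction $2^{-i}$ of the $(i+1)$-blocks have phase in $\Gamma_i$;
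\item for some $i<k$ with $b_i>k^{1/4}$, more than a fraction $2^{-i}$ of the $(i+1)$-blocks have phase in $B_i^*$.
\end{itemize}
By \eqref{eq:second}, Lemma~\ref{lem:sample} and Markov's inequality, for large $k$,
\[
|Y_k|\le\frac{k^2}{M_k}+\sum_{i\ge k/2}2^iM_i^{-1/2}+\sum_{b_i>k^{1/4}}2^ie^{-\sqrt{M_i}}\le2^{-k^4}.
\]

\emph{Step 2: the initial scale.} Let $\phi_i'(x)$ count the $j\in F_i\cap[0,\ell_i)$ with $g(x_j)\ne0$. By \eqref{eq:jump} there is $c_1>0$ with $\int\phi_i'\ge c_1M_i^2$ for large $i$. Given $k_0$, set
\[
\beta=\frac{c_1^2}{16k_0^2},\qquad\kappa_{k_0}=\frac{c_1}5,\qquad\kappa_{i+1}=\frac{2^{-i}\kappa_i}{100}.
\]
Fix $k_0$, independently of $E$ and $\lambda$, so large that $\beta>6\cdot2^{-k_0}$ and that for $i\ge k_0$ all the preceding estimates hold, $2|\Gamma_i|$ and $2|B_i^*|$ are at most $2^{-i}$, and $2^{-i}\kappa_i\ge M_i^{-1/10}$.

By \eqref{eq:second} and the Paley--Zygmund inequality, $\phi'_{k_0}\ge c_1M_{k_0}^2/2$ on a set of measure at least $4\beta$. Let $\cE_\lambda$ be the set of $E$ for which
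\[
\big|\{x:\ T_{[j,j')}e\wedge e=0\text{ for some }0\le j<j'<\ell_{k_0}\}\big|\ge\beta .
\]
A given $x$ lies in this set for at most $\ell_{k_0}^3$ energies. So $\#\cE_\lambda\le\ell_{k_0}^3/\beta$.

Fix $\lambda\ne0$ and $E\notin\cE_\lambda$. Pair off consecutively the sites counted by $\phi'_{k_0}$. On a set of measure at least $3\beta$ this gives at least $\kappa_{k_0}M_{k_0}^2$ pairs, all with $D\ne0$. So for some $s>0$ they all have $|D|>s$ on a set of measure at least $2\beta$.

Put $s_i=8^{k_0-i}s$, and call an $i$-block $I$ \emph{rich} if $n_i(I,s_i)\ge\kappa_iM_i^2$. The sets $\{h=0\}$ and $\{|h|=\delta_{k_0}\}$ are null, so the phases of rich $k_0$-blocks contain an open set of measure at least $2\beta$. Let $z_i$ be the fraction of $i$-blocks in $[0,\ell_k)$ that are not rich. By unique ergodicity,
\begin{equation}\label{eq:start}
z_{k_0}\le1-\beta\qquad\text{for all large }k\text{ and all }x .
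\end{equation}

\emph{Step 3: sampling rarely fails.} For $i\ge k_0$ let $\nu_i=2^{-i}\kappa_iM_iM_{i+1}^2$. Then $\nu_i\ge M_i^2$ and $\nu_i/(100M_i)=\kappa_{i+1}M_{i+1}^2$. Let $B_i$ be the set of phases outside $\Gamma_i$ for which $n_i(\Lambda_i,s_i)\ge\nu_i$ but the $(i+1)$-block $\Lambda_i$ is not rich.

Let $\theta$ be a H\"older exponent of $f_\pm$. If $x$ and $x'$ have the same $i$-pattern, then their values of $D$ on $\Lambda_i$ differ by at most $e^{CN_i}\|x-x'\|^\theta$. Put $\rho_i'=2^{-pN_i^2}$. For a large integer $p=p(E,\lambda)$ and all $i\ge k_0$, we have $\rho_i'\le\rho_i$, and the difference is at most $s_i/8$ when $\|x-x'\|\le\rho_i'$. So if $x\in B_i$, then \eqref{eq:sample} fails, with threshold $s_i/2$, on the whole cube of $\cD(\rho_i')$ containing $x$. Thus $B_i$ is covered by a union of such cubes that is contained in $B_i^*$.

We claim that for large $k$, all $x\notin Y_k$ and all $k_0\le i<k$, each of $\Gamma_i$ and $B_i$ contains the phases of at most a fraction $2^{-i}$ of the $(i+1)$-blocks. The definition of $Y_k$ leaves two cases: $\Gamma_i$ with $i<k/2$, and $B_i$ with $b_i\le k^{1/4}$.
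\begin{itemize}
\item If $i<k/2$, then $\log(\ell_{i+1}/\rho_i)\le Ck2^{\sqrt{k/2}}=o(b_k)$.
\item If $b_i\le k^{1/4}$, then $i\le(\log_2k)^2$ and $\log N_i=o(\sqrt k)$. So $\log(\ell_{i+1}/\rho_i')\le2^{o(\sqrt k)}=o(b_k)$.
\end{itemize}
Since $\ell_k\ge2^{b_k}$, Lemma~\ref{lem:arith}(b) applies in both cases, with $\ell=\ell_{i+1}$ and $n=\ell_k/\ell_{i+1}$. This proves the claim.

\emph{Step 4: induction.} Suppose that at least a fraction $2^{-i}$ of the $i$-blocks inside an $(i+1)$-block $I$ are rich. Then
\[
n_i(I,s_i)\ge2^{-i}(\ell_{i+1}/\ell_i)\kappa_iM_i^2=\nu_i .
\]
So $I$ is rich unless its phase lies in $\Gamma_i\cup B_i$. By Step 3,
\[
z_i\ge(1-2^{-i})(z_{i+1}-2\cdot2^{-i})\ge z_{i+1}-3\cdot2^{-i}.
\]
With \eqref{eq:start} this gives $z_k\le1-\beta+6\cdot2^{-k_0}<1$. There is only one $k$-block, so $[0,\ell_k)$ is rich. For large $k$ both $s_k$ and $\kappa_k$ are at least $M_k^{-1/10}$, so it is $k$-active.
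\end{proof}

\subsection{Absence of double resonances}
Let $J=[t-n,t+n)$ be $k$-admissible. Split it into $J_-=[t-n,t)$, $R=[t,t+\ell_k)$ and $J'=[t+\ell_k,t+n)$. Let $\|\cdot\|_2$ be the Hilbert--Schmidt norm. Call $J$ \emph{resonant} at $(E,\lambda)$ if $|E|,|\lambda|\le k$, the interval $R$ is $k$-active, and
\begin{equation}\label{eq:res}
\|T_R\|_2\le2e^{M_k}\qquad\text{or}\qquad 2\|T_J\|_2\|T_R\|_2^3\le\|T_{J_-}\|_2\|T_{J'}\|_2 .
\end{equation}
Once the signs and the free sites are given, resonance is a closed condition on $(E,\lambda)$. It is determined by the signs of at most $N_k^2$ polynomials of degree at most $CN_k$.

If \eqref{eq:res} fails, then $J$ is $k$-additive. Indeed, $\|\cdot\|\le\|\cdot\|_2\le\sqrt2\|\cdot\|$ gives $X(R)\ge M_k$ and $X(J)\ge X(J_-)+X(J')-3X(R)-\log8$. Moreover $X(J')\ge X([t,t+n))-X(R)$.

Let $Z_k(\lambda)$ be the set of $x$ for which $[-W_k,W_k)$ contains two disjoint $k$-admissible intervals that are resonant at $(E,\lambda)$ for the same $E$.

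\begin{proposition}\label{prop:double}
Almost surely, $\sup_\lambda|Z_k(\lambda)|\le M_k^{-1/2}$ for all large $k$.
\end{proposition}
\begin{proof}
We drop the index $k$. Fix $x$ and consider the \emph{groups} $\Delta_i=[(2i-1)W,(2i+1)W)$, $0\le i<M^8$. Their union has length at most $N$, so Lemma~\ref{lem:free} applies to it. In Steps 1--3 we condition on $\fF$ and work on $G$. The signs of the free sites are then independent fair coins.

\emph{Step 1: one interval.} Fix $J$ and $|E|,|\lambda|\le k$, and condition also on the signs outside $R$. If no choice of the signs in $R$ makes $R$ active, then $J$ is not resonant. Otherwise fix such a choice and a corresponding family of at least $M^{19/10}$ pairs. Since $R$ has at most $M^{5/2}$ free sites, at least half of the disjoint intervals $[j_i,j_i']$ contain at most $2M^{3/5}$ of them.

Let $\pi$ be the unitary representation of the appendix. By independence, $\EE\pi(T_R)$ is the product of the averages over these intervals and over the stretches between them. Each factor has norm at most $1$. So Lemma~\ref{lem:gap} gives
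\[
\|\EE\pi(T_R)\|\le\exp\big(-cM^{19/10}M^{-1/5}M^{-3/5}\big)=\exp(-cM^{11/10}).
\]

By the singular value decomposition there are unit vectors $u,v$, depending only on $T_{J'}$ and $T_{J_-}$, with $\|T_J\|\ge\|T_{J'}\|\,\|T_{J_-}\|\,|T_Rv\wedge u|$. So the second inequality in \eqref{eq:res} implies $|T_Rv\wedge u|\le\|T_R\|^{-3}$. Since $\log\|T_R\|\le N$, Lemma~\ref{lem:anti} shows that $J$ is resonant with probability at most
\[
(4e^{2M}+CN^2)\exp(-cM^{11/10})\le e^{-2M}.
\]

\emph{Step 2: all energies.} Fix $\lambda$. The set of $E$ at which $J$ is resonant is a union of at most $N^C$ compact intervals. For disjoint intervals $J$ these sets are independent. If two of them meet, then an endpoint of one lies in the other. By Step 1 this has probability at most $N^Ce^{-2M}$. Summing over pairs of intervals, a given group contains a double resonance with probability at most $e^{-M}$. Different groups are independent.

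\emph{Step 3: all couplings.} Call a group \emph{light} if it has at most $M^7$ free sites. For a given choice of signs in a group, the points $(E,\lambda)$ of double resonance form a union of at most $N^C$ cells. Their projection to the $\lambda$-axis is a union of at most $N^C$ intervals.

Collect the endpoints of these intervals over all light groups and all choices of signs in each. They cut $\R$ into at most $4^{M^7}$ points and open intervals, which are determined by $\fF$. It suffices to test one $\lambda$ in each. Hence the probability that, for some $\lambda$, at least $M^7$ light groups contain a double resonance is at most
\[
4^{M^7}\binom{M^8}{M^7}e^{-M\cdot M^7}\le(4eMe^{-M})^{M^7}\le1/M .
\]

\emph{Step 4: integration.} Unconditionally, a group fails to be light with probability at most $2W\delta/M^7=2/M$. Together with $\PP(G^c)\le3/M$ this gives
\[
\EE\,\sup_\lambda M^{-8}\#\{0\le i<M^8:\ x+2iW\alpha\in Z_k(\lambda)\}\le7/M .
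\]
The integral of this supremum over $x$ is at least $\sup_\lambda|Z_k(\lambda)|$. Markov's inequality and Borel--Cantelli finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Take $\cE=\cE_\lambda$ and $\Omega_k=Y_k\cup Z_k(\lambda)$. Let $E\notin\cE$, let $k$ be large, and consider two intervals as in $\cB$. By Proposition~\ref{prop:active}, $[t,t+\ell_k)$ and $[t',t'+\ell_k)$ are $k$-active. If neither interval were $k$-additive, both would be resonant. Both lie in $[t-W_k,t+W_k)$, so this would give $x_t\in Z_k(\lambda)$, a contradiction.
\end{proof}

\section{Proofs of the main theorems}\label{sec:thms}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
By Sard's theorem and the presence of $\zeta_0$, zero is almost surely a regular value of $h$. If $f$ is discontinuous, then $g\ne0$ at some point of the hypersurface $\{h=0\}$. Using $h$ as a coordinate near that point, we obtain \eqref{eq:jump}. Now apply Theorem~\ref{thm:B} and Proposition~\ref{prop:main}.
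\end{proof}

\begin{lemma}\label{lem:gordon}
Let $|h(y)-h(y')|\le C\|y-y'\|^\gamma$, and suppose that $|\{|h|\le\delta\}|\le C\delta$ for all $\delta>0$ and $0<|\{h>0\}|<1$. If $\gamma\omega(\alpha)>1$, $f=\mathbf 1_{\{h>0\}}$ and $\lambda\neq0$, then $H_\lambda(x)$ has purely singular continuous spectrum for almost every $x$.
\end{lemma}
\begin{proof}
We follow \cite{DP}. The set of $x$ with $\sigma_j\ne\sigma_{j+q}$ for some $-q\le j<q$ has measure at most $Cq\|q\alpha\|^\gamma$. These numbers are summable along a sequence of $q$. So for almost every $x$ there are infinitely many $q$ with $T_{[-q,0)}=T_{[0,q)}=T_{[q,2q)}$. For these $q$, the Cayley--Hamilton theorem gives Gordon's inequality
\[
\max\{|\Psi(-q)|,|\Psi(q)|,|\Psi(2q)|\}\ge|\Psi(0)|/2 .
\]
This excludes eigenvalues. Every rotation by $q\alpha$ is ergodic, so the potential is almost surely not periodic. By Kotani's theorem \cite{Ko}, a nonperiodic ergodic potential with finitely many values almost surely has no absolutely continuous spectrum.
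\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Part (1) is Theorem~\ref{thm:1} with $f_+=1$ and $f_-=0$. For part (2), Lemma~\ref{lem:gordon} applies with $\gamma=1$ whenever zero is a regular value of $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
Let $\mu$ be the image of Lebesgue measure under $h$. By Lemma~\ref{lem:density} with $\gamma<\gamma'<1$,
\[
\EE\int\mu([t-\delta,t+\delta])\,d\mu(t)\le C\delta\iint\|y-y'\|^{-\gamma'}\,dy\,dy'\le C\delta .
\]
By Fatou's lemma, almost surely the lower density of $\mu$ is finite $\mu$-almost everywhere. Hence $\mu$ is absolutely continuous \cite[Theorem 2.12]{Ma}. So for almost every $y_0$, the level $t=h(y_0)$ satisfies $0<|\{h>t\}|<1$, and $\delta^{-1}|\{|h-t|\le\delta\}|$ has a finite positive limit as $\delta\to0$. Part (2) follows from Lemma~\ref{lem:gordon} applied to $h-t$.

For part (1), apply Theorem~\ref{thm:B} to $h_0+n$ for all $n\in\Z$, and use Fubini's theorem in $\zeta_0$. Almost surely, its conclusion holds for $h-t$ for Lebesgue almost every $t$, hence for $\mu$-almost every $t$. We have just verified \eqref{eq:jump} for $\mu$-almost every $t$. Proposition~\ref{prop:main} completes the proof.
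\end{proof}

\begin{remark}\label{rem:dim}
Consider part (1) of Theorem~\ref{thm:2} or~\ref{thm:3}, and let $p=\lceil3/\gamma\rceil$. Outside a set of phases of measure $Cn^{-2}$, the potential on $[-n,n]$ does not change when $x$ is moved to the nearest point of $n^{-p}\Z^d$. So for almost every $x$, each eigenvalue lies, for some $c>0$ and all large $n$, within $e^{-cn}$ of a fixed set of at most $3n^{pd+1}$ points. The energies with this property form a set of Hausdorff dimension zero that does not depend on $x$. It therefore carries the density of states.
\end{remark}

\appendix
\section{Estimates for random matrices}

Let $\pi(A)\phi=\phi\circ A^{-1}$ be the unitary representation of $\mathrm{SL}(2,\R)$ on $L^2(\R^2)$. The next two lemmas adapt the method of \cite{SVW,Go} to sparse free sites.

\begin{lemma}\label{lem:gap}
Suppose that the signs at $r$ sites $j=j_1<\dots<j_r=j'$ are independent fair coins and that the other signs in $[j,j']$ are fixed. Let $0<s\le1$. If $|D(j,j')|\ge s$ for at least one choice of the signs, then
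\[
\|\EE\pi(T_{[j,j'+1)})\|\le\exp(-cs^2/r)
\]
with an absolute constant $c>0$.
\end{lemma}
\begin{proof}
Put $j_{r+1}=j'+1$, and let $B_i$ be the matrix $T_{[j_i,j_{i+1})}$ for that choice of signs. Changing the sign at $j_i$ replaces $B_i$ by $B_iU_i$, where
\[
U_iw=w\pm\lambda g(x_{j_i})(w\wedge e)e .
\]
Let $\phi_1$ be a unit vector in $L^2(\R^2)$. Define
\[
\phi_{i+1}=\tfrac12\pi(B_i)\big(\phi_i+\pi(U_i)\phi_i\big),\qquad d_i=\|\pi(U_i)\phi_i-\phi_i\|,\qquad\Sigma=\sum_{i=1}^rd_i .
\]
Then $\phi_{r+1}=\EE\pi(T_{[j,j'+1)})\phi_1$. By the parallelogram law,
\begin{equation}\label{eq:par}
\|\phi_{r+1}\|^2=1-\tfrac14\sum d_i^2\le1-\Sigma^2/(4r).
\end{equation}

Let $B=B_{r-1}\cdots B_1$. Since $\|\phi_{i+1}-\pi(B_i)\phi_i\|=d_i/2$, we have $\|\phi_r-\pi(B)\phi_1\|\le\frac12\sum_{i<r}d_i$. Hence both $U=U_1$ and $U'=B^{-1}U_rB$ move $\phi_1$ by at most $\Sigma$.

Use coordinates $(u,u')$ in the basis $e$, $B^{-1}e$. Then $U(u,u')=(u+tu',u')$ and $U'(u,u')=(u,u'+t'u)$, where
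\[
|t|=|\lambda g(x_j)(Be\wedge e)|,\qquad|t'|=|\lambda g(x_{j'})(Be\wedge e)| .
\]
Both are at least $s$, because $|g|\le1$. Let $n=\lceil2/s\rceil$, $\mathcal C=\{|u|<|u'|\}$ and $\mathcal C'=\{|u|>|u'|\}$. The sets $U^{n}\mathcal C$ and $U^{-n}\mathcal C$ are disjoint subsets of $\mathcal C'$. Likewise $(U')^{n}\mathcal C'$ and $(U')^{-n}\mathcal C'$ are disjoint subsets of $\mathcal C$.

Each of these four maps changes the probability measure $m=|\phi_1|^2\,dw$ of a set by at most $2n\Sigma$. So
\[
m(\mathcal C')\ge2m(\mathcal C)-4n\Sigma,\qquad m(\mathcal C)\ge2m(\mathcal C')-4n\Sigma .
\]
Adding these gives $\Sigma\ge1/(8n)\ge s/24$. Now use \eqref{eq:par}.
\end{proof}

\begin{lemma}\label{lem:anti}
Let $A$ be a random element of $\mathrm{SL}(2,\R)$ with $\log\|A\|\le N$, where $N\ge1$, and let $\varrho=\|\EE\pi(A)\|$. Then $\EE\|A\|^{-2}\le\varrho$, and for all unit vectors $u,v$,
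\[
\PP\big(|Av\wedge u|\le\|A\|^{-3}\big)\le CN^2\varrho .
\]
\end{lemma}
\begin{proof}
For $Q,Q'\subset\R^2$ of finite area,
\begin{equation}\label{eq:coef}
\EE|AQ\cap Q'|=\langle\EE\pi(A)\mathbf 1_Q,\mathbf 1_{Q'}\rangle\le\varrho\sqrt{|Q||Q'|}.
\end{equation}
If $Q=Q'$ is the unit disc, then $AQ\cap Q'$ contains the disc of radius $\|A\|^{-1}$. This gives the first claim.

For the second, split the event according to the powers of two $P,p$ with $P\le\|A\|<2P$ and $p\le|Av|<2p$. There are at most $CN^2$ choices, and $1/(4P)<p<2P$. Fix one of them. The identity
\[
(Av\wedge Av^\perp)u+(Av^\perp\wedge u)Av+(u\wedge Av)Av^\perp=0,
\]
together with $|Av\wedge u|\le P^{-3}$, gives $|Av^\perp\wedge u|\le3/p$. Hence $A$ maps
\[
Q=\{av+bv^\perp:\ |a|\le1,\ |b|\le P^{-2}\}\quad\text{into}\quad Q'=\{au+bu^\perp:\ |a|\le10p,\ |b|\le5/(pP^2)\}.
\]
Since $|Q'|=50|Q|$, \eqref{eq:coef} bounds the probability of this part of the event by $\sqrt{50}\,\varrho$.
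\end{proof}

\end{document}
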